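\documentclass[12pt]{article}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\E}{\mathbb E}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\G}{\mathbb G}
\newcommand{\bP}{\mathbf P}
\newcommand{\cT}{\mathcal T}
\newcommand{\cL}{\mathcal L}
\newcommand{\cE}{\mathcal E}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cF}{\mathcal F}
\newcommand{\cB}{\mathcal B}
\newcommand{\cA}{\mathcal A}
\newcommand{\bra}{\langle}
\newcommand{\ket}{\rangle}
\newcommand{\Av}{\operatorname{Av}}
\newcommand{\Esc}{\operatorname{Esc}}
\newcommand{\Capa}{\operatorname{Cap}}

\begin{document}
\title{Delocalisation of Balanced Random Quantum Walks}
\author{Claude}
\date{Autonomous unpublished manuscript}
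\maketitle

\begin{abstract}
We study quantum walks with independent uniform random phases and a coin matrix whose entries have equal moduli. Asch and Joye bounded their localisation length from below by $2d^2+O(d)$ on the tree of degree $2d$, and by $1/\ln 2$ on $\Z^d$. We prove that this length is infinite on the tree for every $d\geq2$, and on $\Z^d$ for every sufficiently large $d$. In both cases, and for every balanced coin, the spectrum is almost surely purely absolutely continuous. The proofs represent the averaged dynamics by a self-interacting classical walk, which we show to be transient.
\end{abstract}

\section{Introduction}

Random quantum walks are unitary counterparts of the Anderson model, in which a coin matrix plays the part of the disorder strength. Localisation is known in one dimension \cite{JM}, for coins near suitable permutation matrices on $\Z^d$ \cite{J}, and in a similar regime on general graphs \cite{JSW}. On trees, Hamza and Joye \cite{HJ} found absolutely continuous spectrum near other permutation matrices, in analogy with results for the Anderson model \cite{K,AW}. Random scattering networks on trees had been studied earlier by physicists \cite{Sh,CS}. On the lattice, a recent preprint \cite{O} obtains an interval of absolutely continuous spectrum for the self-adjoint Anderson model at weak disorder and $d\geq3$. It does not treat quantum walks, and we do not use it.

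A Balanced Random Quantum Walk (BRQW) has uniformly distributed phases and a coin whose entries all have modulus $(2d)^{-1/2}$. Its phase disorder is thus maximal, and its coin is far from every permutation matrix. Asch and Joye \cite{AJ} expressed its localisation length $\cL$ through sums over paths. They deduced that $\cL\geq 2d^2+O(d)$ on the tree $\cT_{2d}$ of degree $2d$, and that $\cL\geq1/\ln2$ on $\Z^d$. They left open whether $\cL$ diverges with $d$ on the lattice. We know of no later improvement of these bounds.

We prove that $\cL=\infty$, and that the spectrum is almost surely purely absolutely continuous and fills the unit circle. Theorem \ref{tree} gives this on $\cT_{2d}$ for all $d\geq2$, which is the full range since $d=1$ is localised. Theorem \ref{lattice}, our main result, gives it on $\Z^d$ for all $d\geq d_0$. The absolute constant $d_0$ is not computed, and the lattices with $2\leq d<d_0$ remain open.

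Section \ref{classical} starts from the phase contents of \cite{AJ}. By unitarity, their weights are the distributions of a classical process, in the spirit of Bell's jump processes \cite{B}. Its transience implies the spectral statement, and on the tree transience follows from a short recursion. Section \ref{zd} treats the lattice by induction on the number of visited sites. Induction on scales, with restarts in unexplored territory, was used for another self-interacting walk by Elboim and Sly \cite{ES}. Our induction step relies instead on the linearity of the quantum evolution, and on an entropy estimate that uses a form of Forster's isotropic position \cite{F}.

\section{Balanced Random Quantum Walks}

\subsection{The walks on $\cT_{2d}$ and $\Z^d$}

Let $\G^d$ be $\cT_{2d}$ or $\Z^d$, viewed as a Cayley graph with root $0$, and put $q=2d$. Let $\cE$ be its set of oriented edges. An edge $e$ has a tail $e^-$, a head $e^+$, and one of $q$ labels. We identify the state $x\otimes\tau$ of \cite{AJ} with the vector $|e\ket\in l^2(\cE)$, where $e$ has head $x$ and label $\tau$.

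A coin $C\in U(q)$ is \emph{balanced} if all its entries have modulus $q^{-1/2}$. Write $C_{fe}$ for the entry given by the labels of $f$ and $e$. The BRQW is
\[
U_\omega=DU_0,\qquad U_0|e\ket=\sum_{f:\,f^-=e^+}C_{fe}|f\ket,\qquad D|e\ket=z_e|e\ket,
\]
where the $z_e=e^{i\omega_e}$ are independent and uniform on the unit circle.

\subsection{Localisation length}

Let $|X|$ be multiplication by the distance to the root. As in \cite{AJ}, $1/\cL$ is the supremum of the $\alpha\geq0$ for which
\[
\sup_n\E\|e^{\alpha|X|/2}U_\omega^n\psi_0\|^2<\infty,
\]
where $\psi_0$ is a basis vector at the root. If the spectrum is almost surely purely absolutely continuous, then $U_\omega^n\psi_0\to0$ weakly. By Fatou's lemma the expectation then diverges for every $\alpha>0$, so $\cL=\infty$ whichever norm is used on $\Z^d$.

\section{From BRQW to a Classical Walk}\label{classical}

\subsection{The walker}

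A path is a sequence of edges $(e_1,\dots,e_n)$ with $e_i^+=e_{i+1}^-$. Its \emph{content} is $m=\sum_i1_{e_i}$. Let $a(e,m,f)$ be the sum of $\prod_{i<n}C_{e_{i+1}e_i}$ over the paths with content $m$, first edge $e$ and last edge $f$. Counting in- and out-degrees shows that $e$ and $m$ determine the final vertex $v$. For $f^-=v$ we have
\begin{equation}\label{rec}
a(e,m+1_f,f)=\sum_{g:\,g^+=v}C_{fg}\,a(e,m,g).
\end{equation}

The \emph{walker with first edge $e$} is the random path which, when its current content is $m$, takes the next edge $f$ with probability
\begin{equation}\label{step}
\frac{|a(e,m+1_f,f)|^2}{\sum_g|a(e,m,g)|^2}.
\end{equation}
These numbers sum to one because $C$ is unitary. If $a(e,m,g)\neq0$ for only one $g$, the step is uniform because $C$ is balanced.

The \emph{walker from a vertex} has a uniformly chosen first edge leaving that vertex. We write $\bP$ for its law, $x_0,x_1,\dots$ for its positions, and $\varrho$ for its first return time to $x_0$. The position $x_n$ is \emph{new} if it differs from $x_0,\dots,x_{n-1}$. The \emph{backward walker} is defined in the same way, moving against the edges with the transposed coin. It is itself the walker of a balanced coin.

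\begin{lem}\label{walker}
\begin{enumerate}
\item[(i)] The walker with first edge $e$ has content $m$ and last edge $f$ at time $|m|$ with probability $|a(e,m,f)|^2$.
\item[(ii)] (Reversal.) The walker from $e^-$ and the backward walker from $f^+$ produce the triple $(e,m,f)$ with the same probability.
\item[(iii)] (Renewal.) Condition on a past in which $x_n$ is new. Up to and including its next visit to $\{x_0,\dots,x_{n-1}\}$, the walker moves as a walker with first edge $e_n$. Up to and including its next visit to $\{x_0,\dots,x_n\}$, it moves as a walker from $x_n$.
\item[(iv)] On $\Z^d$, $\ \bP(\varrho>\tau,\ \#\{x_0,\dots,x_\tau\}\leq n)\leq n/\tau$.
\end{enumerate}
\end{lem}

\begin{proof}
Part (i) follows by induction from (\ref{step}). Both probabilities in (ii) then equal $q^{-1}|a(e,m,f)|^2$.

For (iii), let $m$ be the content at time $n$. Let $m'$ be the content of a path that starts with $e_n$ and then avoids $\{x_0,\dots,x_{n-1}\}$. In $m+m'-1_{e_n}$, the only edge between this set and its complement is $e_n$, and it occurs once. Hence
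\[
a(e_1,m+m'-1_{e_n},f)=a(e_1,m,e_n)\,a(e_n,m',f).
\]
By (\ref{rec}), the first factor cancels in (\ref{step}). For the second assertion, use in addition that
\begin{equation}\label{first}
a(e,1_e+m',f)=C_{e'e}\,a(e',m',f)
\end{equation}
when $e'$ is the only edge of $m'$ leaving $e^+$.

For (iv), reversal and translation show that $\bP(\varrho>j,\ \#\{x_0,\dots,x_j\}\leq n)$ is the probability that the backward walker is at a new vertex at time $j$ and has seen at most $n$ vertices. These probabilities decrease in $j$, and their sum is at most $n$.
\end{proof}

\subsection{Scattering matrices}

Given $\Lambda\subset\cE$, call its edges \emph{closed} and the other edges \emph{open}. Let $P_\Lambda$ be the coordinate projection and $D_\Lambda=DP_\Lambda$. For $\Lambda\subset\Lambda'$, define on $l^2(\Lambda^c)$
\begin{equation}\label{SW}
S^\Lambda=P_{\Lambda^c}\sum_{j\geq0}(U_0D_\Lambda)^jU_0,\qquad
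W_{\Lambda'\Lambda}=P_{\Lambda'^c}\sum_{j\geq0}\big(S^\Lambda D_{\Lambda'\setminus\Lambda}\big)^j .
\end{equation}
After the substitution $z\to\zeta z$, $|\zeta|<1$, the first series is the transfer function of a unitary operator, hence an analytic function of $\zeta$ with contractive values. Radial limits and rotation invariance therefore define $S^\Lambda$ almost surely as a contraction. On a finite graph it is unitary.

We write $S^\Lambda_{ef}=\bra f|S^\Lambda e\ket$, with the source first. The Fourier coefficient of $z^m$ in $S^\Lambda_{ef}$ is $a(e,1_e+m+1_f,f)$, for $m$ supported in $\Lambda$. Thus $\E|S^\Lambda_{ef}|^2$ is the probability that $f$ is the next open edge used by the walker with first edge $e$.

The operator $W_{\Lambda'\Lambda}$ continues a wave until it reaches an edge outside $\Lambda'$. We apply it to square integrable vectors $\psi$ that may depend on the phases $z_\Lambda$ in $\Lambda$, but not on the other phases. Its $j$-th term is homogeneous of degree $j$ in the newly closed phases, so the terms are orthogonal. With $\psi^{(j)}=(S^\Lambda D_{\Lambda'\setminus\Lambda})^j\psi$ we have $\|P_{\Lambda'^c}\psi^{(j)}\|^2\leq\|\psi^{(j)}\|^2-\|\psi^{(j+1)}\|^2$. Hence
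\begin{equation}\label{contr}
\E\big[\|W_{\Lambda'\Lambda}\psi\|^2\,\big|\,z_\Lambda\big]\leq\|\psi\|^2 .
\end{equation}
Comparing path expansions gives $W_{\Lambda''\Lambda'}W_{\Lambda'\Lambda}=W_{\Lambda''\Lambda}$, and $S^{\Lambda'}=W_{\Lambda'\Lambda}S^\Lambda$ on $l^2(\Lambda'^c)$. In particular, closing one edge $u$ replaces $S_{ef}$ by
\begin{equation}\label{close}
S_{ef}+wS_{eu}S_{uf},\qquad w=\frac{z_u}{1-z_uS_{uu}}.
\end{equation}

The following criterion rests on two standard tools, a zero-one law and spectral averaging \cite{Si}.

\begin{prop}\label{crit}
If $\bP(\varrho=\infty)>0$, then almost surely the spectrum of $U_\omega$ is the unit circle and is purely absolutely continuous.
\end{prop}

\begin{proof}
Let $s_e=S^{\cE\setminus\{e\}}_{ee}$. A walker that does not return to $e^-$ does not use $e$ again, so $\E|s_e|^2<1$ for some $e$.

Suppose $f^-=e^+$, and let $S=S^{\cE\setminus\{e,f\}}$. The entry $S_{ef}$ is almost surely nonzero, being the boundary value of a bounded analytic function equal to $C_{fe}$ at $\zeta=0$. If $|s_f|<1$, then $S$ is not unitary. Closing $f$ as in (\ref{close}) gives
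\[
1-|s_e|^2=\big\|(1-S^*S)^{1/2}\big(|e\ket+wS_{ef}|f\ket\big)\big\|^2,
\]
which then vanishes for at most one value of $z_f$. So $|s_f|<1$ implies $|s_e|<1$ almost surely. By connectedness and ergodicity, $|s_e|<1$ almost surely for all $e$.

Decomposing paths at their visits to $e$ gives
\[
\bra e|(1-\zeta U_\omega)^{-1}e\ket=(1-b)^{-1},\qquad b=\zeta z_es_e(\zeta z).
\]
The spectral measure $\mu_e$ of $|e\ket$ thus has Poisson integral $(1-|b|^2)/|1-b|^2$ at $\bar\zeta$. Its average over $z_e$ is normalised Lebesgue measure. Let $\mathcal N$ be the set of points $\bar\zeta$ of the circle at which $s_e(r\zeta z)$ fails to have a limit of modulus less than one as $r\uparrow1$. This set carries the singular part of $\mu_e$ and does not depend on $z_e$. By rotation invariance and Fubini's theorem it is almost surely Lebesgue null. Averaging over $z_e$ gives $\mu_e(\mathcal N)=0$ almost surely. Off $\mathcal N$, the density of $\mu_e$ is positive.
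\end{proof}

\subsection{Delocalisation on $\cT_{2d}$}

\begin{thm}\label{tree}
For every BRQW on $\cT_{2d}$ with $d\geq2$, the spectrum is almost surely the unit circle and is purely absolutely continuous. In particular $\cL=\infty$.
\end{thm}

\begin{proof}
Let $\rho_R$ be the maximum over $e$ of the probability that the walker with first edge $e$ returns to $e^-$ while staying within distance $R$ of it. Then $\rho_0=0$. Call the neighbours of $e^+$ other than $e^-$ its children.

The first step from $e^+$ is uniform. As long as the walker has visited only one child and has not returned to $e^-$, later steps from $e^+$ are uniform too. Indeed, every path with the current content must end with the edge from that child. So the first choice different from that child is $e^-$ with probability at most $1/(q-1)$, and is a second child with probability at most $(q-2)/(q-1)$. By renewal at the first visit to each of these two children,
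\[
\rho_{R+1}\leq\frac1q+\frac{q-1}q\,\rho_R\Big(\frac1{q-1}+\frac{q-2}{q-1}\rho_R\Big).
\]
The right side increases with $\rho_R$ and has the fixed point $1/(q-2)$. Hence $\bP(\varrho<\infty)\leq1/(q-2)<1$, and Proposition \ref{crit} applies.
\end{proof}

\section{Delocalisation on $\Z^d$}\label{zd}

\begin{thm}\label{lattice}
There is an absolute constant $d_0$ such that, for every BRQW on $\Z^d$ with $d\geq d_0$, the spectrum is almost surely the unit circle and is purely absolutely continuous. In particular $\cL=\infty$.
\end{thm}

Let $v_0=0,v_1,v_2,\dots$ be the successive new vertices of the walker from $0$. For $n\geq1$ and $y\neq0$, let $g_n(y)$ be the probability that $v_n$ is reached before time $\varrho$ and equals $y$. Let $g_n(0)$ be the probability that $\varrho<\infty$ and $v_n$ is the last new vertex before $\varrho$. We prove by induction on $N$ that
\begin{equation}\tag{$H_N$}
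g_n(y)\leq n^{-3}\quad\text{for all $n\leq N$, all $y$ and all balanced $C\in U(q)$.}
\end{equation}

Steps from new vertices are uniform, so step $j$ is the first to revisit a vertex with probability at most $j/q$. Summing over $j\leq n+1$, and adding $1/q$ for a uniform step onto $y$, gives $g_n(y)\leq4n^2/q$. Thus $(H_N)$ holds for $N\leq N_0=\lfloor(q/4)^{1/5}\rfloor$. Moreover,
\[
\varepsilon_d=\sum_{n\geq1}(2n+1)\min(n^{-3},4n^2/q)\longrightarrow0\qquad(d\to\infty).
\]
If $(H_N)$ holds for all $N$, then $\bP(\varrho<\infty)\leq\varepsilon_d$, and Proposition \ref{crit} proves the theorem.

From now on we fix $N\geq N_0$, assume $(H_N)$, and put
\[
\ell=\lfloor N^{1/30}\rfloor,\qquad L=\ell^2,\qquad\delta=N^{-12}.
\]
We take $d$ large, so that $\ell$ is large and $q\leq N^6$. Constants $c>0$ and $O(1)$ are absolute. The symbol $o(1)$ refers to $d\to\infty$, uniformly in $N$, $C$ and all other data.

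The plan is as follows. By $(H_N)$, two walkers rarely meet. We deduce that a wave crossing a layer of width $L$ puts, on average, a fraction $c/\ell$ of its squared norm into a part with coordinates at most $\delta$. We split off such a part in each of $L$ layers. Almost nothing remains at the end, and no part that was split off can refocus on a given site in time $N^5$.

\subsection{Two walkers}

Let $Z$ contain each edge independently with probability $\eta\in[1/\ell,1]$. Given a deterministic set $\Gamma\subset\cE$, close the edges of $\Gamma\setminus Z$. An \emph{excursion} is a walker from a vertex, stopped after its first open edge. Independent excursions use independent copies of $Z$. By Lemma \ref{walker}(iv), a walker almost surely returns to its start or finds infinitely many new vertices. An excursion visits more than $L/10$ vertices with probability at most $(1-\eta)^{L/10-2}=o(1)$.

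\begin{lem}\label{two}
(i) Run two independent walkers, each forward or backward and from any vertex, until each has reached its vertex $v_N$. With probability $1-o(1)$, neither returns to its start, and $x_i\neq x'_j$ for all $(i,j)\neq(0,0)$.

(ii) Let $S=S^{\Gamma\setminus Z}$. Put $p_{ef}=|S_{ef}|^2$ for distinct open $e,f$, and $p_{ef}=0$ otherwise. Condition on an edge $u$ being open. Each of the three measures
\[
\E[p_{ue}p_{uf}],\qquad\E[p_{eu}p_{fu}],\qquad\E[p_{eu}p_{uf}]
\]
on pairs $(e,f)$ is within $o(1)$, in total variation, of the law of the last edges of two independent excursions. A factor $p_{u\,\cdot}$ corresponds to a forward excursion from $u^+$, and a factor $p_{\cdot\,u}$ to a backward excursion from $u^-$.
\end{lem}

\begin{proof}
(i) The probability that $v_i=v'_j$ before either walker returns is at most $\min(n^{-3},4n^2/q)$, where $n=\max(i,j)$. Adding the two return probabilities gives a total of at most $3\varepsilon_d$.

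(ii) Fix two excursions with last edges $e,f$ and with the avoidance properties in (i). Let $m,m'$ be their contents without the last edges. The monomial $z^{m+m'}$ arises in only one way in the product of the two entries of $S$. Indeed, the excursions share at most their starting vertex, which neither re-enters, so a path within $m+m'$ cannot pass from one to the other. By (\ref{first}), the squared modulus of its coefficient is the product of the two walker probabilities.

Distinct such pairs $(m,m')$ give distinct monomials. The two excursions use disjoint sets of edges, not containing $u$, so the average over $Z$ factorises. By Parseval's identity, our measure dominates the independent law restricted to these pairs. That restriction has mass $1-o(1)$ by (i), while our measure has mass at most one.
\end{proof}

The lemma also holds on all sufficiently large tori, since the trajectories used in its proof lift to $\Z^d$.

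\subsection{Leaving a slab}

Let $\cQ$ be the set of linear forms $\lambda(x)=\sum_i\lambda_ix^i$ with all $|\lambda_i|\leq1$, and with $|\lambda_i|=1$ for all but at most one $i$. It is the union of the edges of a cube, so it is connected and $\cQ=-\cQ$.

\begin{lem}\label{slab}
Let $\lambda\in\cQ$ and $\Sigma=\{|\lambda|\leq L^2\}$. The probability that $v_0,\dots,v_N$ exist and all lie in $\Sigma$ is at most $e^{-\ell}$.
\end{lem}

\begin{proof}
Let $\varphi_n$ be the characteristic function of $\lambda(x_n)$. Seen from $x_n$, the content of the first $n$ steps is that of a backward walker. Renewal and Lemma \ref{two}(i) therefore give $\varphi_{2n}=\varphi_n^2+o(1)$ for $n\leq N$. Every characteristic function satisfies $1-|\varphi(2\theta)|^2\leq4(1-|\varphi(\theta)|^2)$. Hence, for $8n\leq N$,
\[
|\varphi_n(2\theta)|^2\leq\tfrac12\quad\Longrightarrow\quad|\varphi_{8n}(\theta)|^2\leq(7/8)^8+o(1)\leq\tfrac12 .
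\]
Starting from $|\varphi_1(\pi/2)|\leq1/d$, we find $k=O(L^6)=O(\ell^{12})$ and $0<\theta\leq1/(20L^2)$ with $|\varphi_k(\theta)|^2\leq1/2$. Then
\[
1-2^{-1/2}\leq|1-\varphi_k(\theta)|\leq\tfrac1{10}+2\,\bP(|\lambda(x_k)|>2L^2).
\]
So a walker from any point of $\Sigma$ leaves $\Sigma$ within $k$ steps, before returning to its start, with probability at least $1/20$.

For a finite set $A\subset\Sigma$ and $v\in A$, let $\Esc(v,A)$ be the probability that the walker from $v$ leaves $\Sigma$ within $k$ steps, before any return to $A$. Put $\Capa(A)=\sum_{v\in A}\Esc(v,A)$. By reversal, $\Capa(A)$ is the sum over $v'\notin\Sigma$ of the probability that the backward walker from $v'$ reaches $A$ within $k$ steps, all of them landing in $\Sigma$. Thus $\Capa$ is increasing. Keeping each point of $A$ independently with probability $1/k$ and averaging, we obtain
\[
\Capa(A)\geq\frac{|A|}{20k}\Big(1-\frac1k\Big)^k\geq\frac{|A|}{80k}.
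\]

Let $A_n=\{v_0,\dots,v_n\}$, and let $G_n$ be the event that $v_n$ exists and $A_n\subset\Sigma$. On $G_n$, put $r_n=\Esc(v_n,A_n)$. By renewal, the probability of $G_{n+k}$ given the past up to $v_n$ is at most $e^{-r_n}$. So for each residue class $J$ modulo $k$ in $\{0,\dots,N-k\}$, the expectation of $1_{G_N}\exp(\sum_{n\in J}r_n)$ is at most one. Since $\Esc(v,A)$ decreases in $A$, on $G_N$ we have
\[
\sum_{n\leq N-k}r_n\geq\Capa(A_{N-k})\geq N/(160k).
\]
Therefore $\bP(G_N)\leq k\exp(-N/(160k^2))\leq e^{-\ell}$.
\end{proof}

\subsection{Spreading of waves}

We need a weak form of Forster's theorem \cite{F}, proved in the Appendix. For a given scalar product, write $\hat\xi=\xi/\|\xi\|$ and $\hat0=0$.

\begin{lem}\label{iso}
Let $\mu$ be a finitely supported measure on $\R^d\setminus\{0\}$, and let $\gamma>0$ satisfy $\mu(V)\leq\gamma\dim V$ for all linear subspaces $V$. Then there is a scalar product for which $\int\bra\hat\xi,v\ket^2d\mu(\xi)\leq2\gamma$ for all unit vectors $v$.
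\end{lem}

\begin{prop}\label{spread}
There is $\eta\in[1/\ell,1/2]$ such that $S=S^{\cE\setminus Z}$ satisfies
\begin{equation}\label{deficit}
\frac1q\sum_{u:\,u^+=0}\E\Big[\sum_{f\in Z\setminus\{u\}}(|S_{uf}|-\delta)_+^2\,\Big|\,u\in Z\Big]=o(1).
\end{equation}
\end{prop}

\begin{proof}
We first work on a large torus, where $S$ is unitary. Close the edges independently at rate one, so that $\eta=e^{-t}$, for $0\leq t\leq T=\ln\ell$. Put $\Av F=\E F/(\eta|\cE|)$, so that $\Av|Z|=1$. With $p$ as in Lemma \ref{two}, and all indices in $Z$, define
\[
\kappa_u=1-|S_{uu}|^2=\sum_ep_{eu}=\sum_fp_{uf},\qquad
\Delta_{euf}=\frac{p_{eu}p_{uf}}{\kappa_u},\qquad
R_{ef}=p_{ef}+\sum_u\Delta_{euf}.
\]
Here $\Delta_{euf}=0$ if $\kappa_u=0$. The row and column sums of $R$ are at most $2$.

Let $\nu$ and $\nu'$ be the measures obtained by summing over triples $(e,u,f)$, with the weights $\Delta_{euf}$ and $p_{eu}p_{uf}$ respectively, and applying $\Av$. Then $\nu'\leq\nu$, and $\nu$ has mass at most one. By Lemma \ref{two}, $\nu'$ has mass $1-o(1)$.

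\smallskip
\emph{Step 1: two steps spread much more than one.} We claim that, for $I\geq2$,
\begin{equation}\label{gain}
\nu\big\{R_{ef}>e^{-I}\max(p_{eu},p_{uf})\big\}\leq e^I o(1).
\end{equation}
Represent differences on the torus by shortest vectors. Let $\mu$ be the sum of the distributions of $f^+-e^+$ and of $f^--e^+$ under $\Av\sum p_{ef}$, restricted to nonzero vectors. Up to $o(1)$, these vectors are the head and tail of the last edge of an excursion from $0$. If its first edge is open, they are a uniform step and $0$. Otherwise, by renewal and Lemma \ref{two}(i), each is a uniform step plus an independent vector, up to $o(1)$ in total variation. An affine subspace of dimension $k$ contains at most $2(k+1)$ of the $q$ steps. So Lemma \ref{iso} applies with $\gamma=o(1)$, and we use the scalar product it provides.

Put $\xi=u^+-e^+$, $\xi'=f^--u^+$ and $\xi''=f^--e^+$. By Lemma \ref{two}(ii), the distribution of $(\xi,\xi')$ under $\nu'$ is within $o(1)$ of a product measure. Hence, outside a set of mass $o(1)$, we have $\xi\neq0$, $\xi''=\xi+\xi'$ and $|\bra\hat\xi,\hat\xi'\ket|\leq1/2$. Considering the longer of $\xi$ and $\xi'$, we get
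\[
\bra\hat\xi,\hat\xi''\ket\geq1/4\qquad\text{or}\qquad\bra\hat\xi',\hat\xi''\ket\geq1/4 .
\]
Let $M_e=\sum_up_{eu}\,\hat\xi\otimes\hat\xi$. Lemma \ref{two}(ii) for two forward excursions, together with Lemma \ref{iso}, gives $\Av\sum_e\operatorname{Tr}M_e^2=o(1)$. So $\Av\sum_e\|M_e\|=o(1)$. Since $\xi''$ does not depend on $u$,
\begin{align*}
\nu'\big\{\bra\hat\xi,\hat\xi''\ket\geq\tfrac14,\ R_{ef}>e^{-I}p_{uf}\big\}
&\leq16e^I\Av\sum_{e,f}R_{ef}\sum_up_{eu}\bra\hat\xi,\hat\xi''\ket^2\\
&\leq32e^I\Av\sum_e\|M_e\|.
\end{align*}
The other alternative is treated in the same way, using two backward excursions from $f^-$ and the column sums of $R$. This proves (\ref{gain}).

\smallskip
\emph{Step 2: an entropy inequality.} Put
\[
h(s)=\ln(1+e^Is/\delta^2),\qquad
\Phi(t)=\Av\sum_{e,f}p_{ef}h(p_{ef}),\qquad
\beta(t)=\Av\sum_{e,f}p_{ef}1_{\{p_{ef}>\delta^2\}} .
\]
By (\ref{close}), closing $u$ adds to $S_{ef}$ a term $b$. Over $z_u$, this term has mean zero and second absolute moment $\Delta_{euf}$. Since $|w|\leq2/\kappa_u$, it satisfies $|b|^2\leq4\Delta_{euf}/\kappa_u$. So $(|S_{ef}|+|b|)^2\leq8R_{ef}/\kappa_u$ for $e\neq f$. The Hessian of $a\mapsto|a|^2h(|a|^2)$ on $\mathbb C$ has norm at most $2h(|a|^2)+10$. By Taylor's formula, for distinct $e,u,f$ the mean increase of $p_{ef}h(p_{ef})$ is at most
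\[
\Delta_{euf}\big(h(R_{ef})+5+\ln(8/\kappa_u)\big).
\]
As $\sum_{e,f}\Delta_{euf}=\kappa_u$, the last two terms contribute $O(1)$ to $\Phi'$. The removal of the terms with an index $u$ contributes $-2\Phi$, and the factor $1/\eta$ in $\Av$ contributes $+\Phi$. Also $\Phi=\int h(p_{eu})\,d\nu=\int h(p_{uf})\,d\nu$. Therefore
\begin{equation}\label{ode}
\Phi'\leq O(1)+\frac12\int\Big([h(R_{ef})-h(p_{eu})]+[h(R_{ef})-h(p_{uf})]\Big)d\nu .
\end{equation}

The positive part of the second bracket is at most $\kappa_uR_{ef}/p_{uf}+\ln(1/\kappa_u)$, whose integral is at most $3$. The same bound holds for the first bracket. Suppose now that $\max(p_{eu},p_{uf})$ exceeds $\delta^2$ and is at least $e^IR_{ef}$. Then the bracket containing this maximum is at most $\ln2-I$. By (\ref{gain}), such triples have mass at least $\beta-e^Io(1)$. Thus (\ref{ode}) gives
\[
\Phi'\leq O(1)-\tfrac12(I-1)\big(\beta-e^Io(1)\big).
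\]
Since $\Phi(T)\geq0$ and $\Phi(0)\leq h(1)\leq I+O(T)$, integration yields
\[
\frac1T\int_0^T\beta\,dt\leq O(1/I)+O(1/T)+e^Io(1).
\]
As $I$ is arbitrary, the left side is $o(1)$.

On the torus, the left side of (\ref{deficit}) is at most $\beta(t)$. It converges to its value on $\Z^d$ as the torus grows. Indeed, $\psi\mapsto\|(|\psi|-\delta)_+\|$ is $1$-Lipschitz, and the monomials with at least $n$ distinct edges have total weight at most $(1-\eta)^n$. By dominated convergence, (\ref{deficit}) holds for some $t\in[1,T]$.
\end{proof}

\subsection{Crossing one layer}

Fix $\eta$ as in Proposition \ref{spread}. Put
\[
\Psi(a)=|a|^2-(|a|-\delta)_+^2,\qquad\Psi_Y(\psi)=\sum_{f\in Y}\Psi(\psi_f).
\]
The function $\Psi$ is convex on $\mathbb C$, and is an increasing concave function of $|a|^2$.

\begin{lem}\label{khin}
Let $\Lambda\subset\Lambda'$ and $Y\cap\Lambda'=\emptyset$. If $\psi$ depends only on $z_\Lambda$ and $\|\psi\|\leq1$, then
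\[
\E\Psi_Y(W_{\Lambda'\Lambda}\psi)\geq\frac12\,\E\sum_{u\in\Lambda'\setminus\Lambda}|\psi_u|^2\,\Psi_Y(S^\Lambda|u\ket).
\]
\end{lem}

\begin{proof}
Condition on $z_\Lambda$. The term $j=1$ of $W_{\Lambda'\Lambda}\psi$ is a Fourier coefficient with respect to a common rotation of the new phases. By Jensen's inequality we may keep this term only. Its coordinate at $f$ is $V=\sum_u\psi_uz_uS^\Lambda_{uf}$. With $\sigma^2=\E|V|^2$ we have $\E|V|^4\leq2\sigma^4$, hence $\E|V|\geq\sigma/\sqrt2$. Convexity, and then concavity in $|a|^2$, give
\[
\E\Psi(V)\geq\Psi(\sigma/\sqrt2)\geq\tfrac12\sum_u|\psi_u|^2\Psi(S^\Lambda_{uf}).\qedhere
\]
\end{proof}

For $\lambda\in\cQ$ and $k\geq0$, let $\Sigma_k=\{|\lambda|\leq kL\}$. Let $B_k$ be the set of edges from $\Sigma_k$ to its complement, and $\Gamma_k$ the set of edges with both ends in $\Sigma_{k+1}\setminus\Sigma_k$. Let $Y$ be obtained from $Z$ by keeping each edge independently with probability $1/2$.

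\begin{prop}\label{layer}
There is $\lambda\in\cQ$ such that, for all $k\geq0$ and all deterministic unit vectors $\psi\in l^2(B_k)$,
\[
\E\Psi_{Y\cap\Gamma_k}\big(S^{\Gamma_k\setminus Y}D\psi\big)\geq c/\ell .
\]
\end{prop}

\begin{proof}
\emph{Step 1: choice of $\lambda$.} The coin need have no symmetry, so we must find a direction in which both halves of the layer can be entered. Take independent forward and backward excursions from $0$, with $\Gamma=\cE$. Let $\cF$ and $\cB$ be the sets of vertices they visit before their last steps. Put $d_\cF(\lambda)=-\min_\cF\lambda\geq0$, and define $d_\cB$ likewise.

Up to translation and an error $o(1)$ in total variation, $\cF$ and $\cB$ have the same law. Indeed, by (\ref{first}) and Lemma \ref{two}(i), both describe the interior vertices of a path between two distinct open edges $e,f$, with weight $q^{-1}|a(e,m,f)|^2\eta(1-\eta)^n$. Here $n$ is the number of distinct interior edges. So the width $d_\cB(\lambda)+d_\cB(-\lambda)$ is at least the corresponding width of $\cF$ with probability at least $1/2-o(1)$.

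The function $\pi(\lambda)=\bP(d_\cB(\lambda)\geq d_\cF(\lambda))$ thus satisfies $\pi(\lambda)+\pi(-\lambda)\geq2/5$. It is upper semicontinuous. The closed set $\{\pi\geq1/5\}$ and its negative cover the connected set $\cQ$, so they intersect. Fix $\lambda$ in the intersection. What follows applies equally to $-\lambda$.

Choose $r$ with $\bP(d_\cF<r)\leq1/10\leq\bP(d_\cF\leq r)$. Then $0\leq r\leq L/10$ and $\bP(d_\cB\geq r)\geq1/10$. When the backward excursion first reaches depth at least $r$, it is at a new vertex. From a new minimum, the next edge is closed and lowers $\lambda$ by one with probability at least $1/6$. Hence
\begin{equation}\label{depth}
\bP(d_\cF\leq r)\geq c,\qquad\bP(d_\cB\geq r+3)\geq c .
\end{equation}

\emph{Step 2: a wave from the boundary reaches an edge from which it spreads.} For $s\in\R$, let $\Gamma(s)$ be the set of edges with both ends in $\{s<\lambda\leq s+L/2\}$. Let $B(s)$ be the set of edges $e$ with $\lambda(e^-)\leq s<\lambda(e^+)$. With $S=S^{\Gamma(s)\setminus Z}$ and $Z_s=Z\cap\Gamma(s)$, put
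\[
J_s(e,u)=1_{\{e\in B(s)\}}\,\E\Big[1_{\{u\in Z_s\}}|S_{eu}|^2\sum_{f\in Z_s\setminus\{u\}}\Psi(S_{uf})\Big].
\]

Let $u^+=0$ and $-r-2\leq s<-r-1$, so that $u\in\Gamma(s)$. Excursions from $u^\pm$ reach the far side of this layer with probability $o(1)$. So by (\ref{depth}), the backward excursion from $u^-$ ends in $B(s)$, and the forward excursion from $u^+$ ends in $Z_s$, each with probability at least $c$. Lemma \ref{two}(ii) gives
\[
\E\Big[\sum_{e\in B(s)}|S_{eu}|^2\sum_{f\in Z_s\setminus\{u\}}|S_{uf}|^2\,\Big|\,u\in Z\Big]\geq c .
\]
The first sum is at most one. Moreover, $S_{uf}$ is the average of $S^{\cE\setminus Z}_{uf}$ over the phases outside $\Gamma(s)$, and $(|a|-\delta)_+^2$ is convex. By (\ref{deficit}), replacing $|S_{uf}|^2$ by $\Psi(S_{uf})$ therefore costs $o(1)$ on average over the $q$ edges $u$. Integrating over $s$, and using $J_{s+\lambda(x)}(e+x,u+x)=J_s(e,u)$, we obtain
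\begin{equation}\label{mtp}
\int_0^1\sum_{e:\,e^-=0}\sum_uJ_s(e,u)\,ds=\int_\R\sum_{u:\,u^+=0}\sum_eJ_s(e,u)\,ds\geq c\,q\eta .
\end{equation}

\emph{Step 3: an arbitrary incoming wave.} Write $\Gamma=\Gamma_k$. A path starting in $B_k$ and continuing in $\Gamma$ cannot re-enter $B_k$. Apply Lemma \ref{khin} with $\Lambda=\Gamma\setminus Y$ and $\Lambda'=\Lambda\cup B_k$. It shows that it suffices to prove
\[
K_b:=\E\Psi_{Y\cap\Gamma}(S^{\Gamma\setminus Y}|b\ket)\geq c\eta\qquad\text{for each }b\in B_k .
\]
Translate $b^+$ to $0$. After changing the sign of $\lambda$ if necessary, $\Gamma$ contains all edges within $\{0\leq\lambda\leq L-1\}$.

Let $0\leq s<1$. No edge leaving $0$ lies in $\Gamma(s)$, so $S^{\Gamma(s)\setminus Y}|b\ket=U_0|b\ket$. Apply Lemma \ref{khin} to $\Gamma(s)\setminus Y\subset\Gamma\setminus Y$, and then to $\Gamma(s)\setminus Z\subset\Gamma(s)\setminus Y$. This gives
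\[
K_b\geq\frac1{4q}\sum_{e\in B(s):\,e^-=0}\E\Psi_{Y\cap\Gamma(s)}\big(S^{\Gamma(s)\setminus Y}|e\ket\big)
\geq\frac1{32q}\sum_{e:\,e^-=0}\sum_uJ_s(e,u).
\]
The first inequality uses that $e\notin Y$ with probability at least $1/2$. The second uses that distinct $u,f\in Z$ satisfy $u\notin Y$ and $f\in Y$ with probability $1/4$. Now integrate over $s$ and use (\ref{mtp}).
\end{proof}

\subsection{Proof of Theorem \ref{lattice}}

It remains to bound $g_{N+1}(y)$. Take $\lambda$ from Proposition \ref{layer}, and put $\tau=N^5$. Let $\cA$ be the set of edges with head in $\{0,y\}$. These edges are never closed. Let $\Lambda_\infty=\cE\setminus\cA$, and let $\Lambda_k$ consist of the edges of $\Lambda_\infty$ with both ends in $\Sigma_k$.

For an edge $e$ leaving $0$, put $F=W_{\Lambda_\infty\emptyset}|e\ket$. The coefficient of $z^m|f\ket$ in $F$ is $a(e,m+1_f,f)$, for $m$ supported in $\Lambda_\infty$ and $f\in\cA$. Let $\Pi$ be the orthogonal projection onto the span of those $z^m|f\ket$ for which $f^+=y$, $m\geq0$, $|m|\leq\tau$, and $m$ is not supported in $\Lambda_L$. By Lemma \ref{walker}(i), Lemma \ref{walker}(iv) and Lemma \ref{slab},
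\begin{equation}\label{reduce}
g_{N+1}(y)\leq\max_e\E\|\Pi F\|^2+(N+2)/\tau+e^{-\ell}.
\end{equation}

\emph{Decomposition of the wave.} Let $\psi_0=P_{B_0}W_{\Lambda_0\emptyset}|e\ket$. Suppose that $k<L$ and that $\psi_k\in l^2(B_k)$ has been defined, depending only on $z_{\Lambda_k}$ and $Y\cap\Lambda_k$. If $y\notin\Sigma_{k+1}\setminus\Sigma_k$, put
\[
\Lambda_k'=\Lambda_k\cup B_k\cup(\Gamma_k\setminus Y),\qquad
\phi_k=W_{\Lambda'_k\Lambda_k}\psi_k=S^{\Gamma_k\setminus Y}D\psi_k .
\]
The last equality holds because the edges re-entering $\Sigma_k$ are still open. Let $\chi_k$ be $\phi_k$ with each coordinate truncated in modulus at $\delta\|\psi_k\|$, keeping its argument. Proposition \ref{layer}, applied conditionally on $\psi_k$, gives
\[
\E\|\phi_k-\chi_k\|^2\leq(1-c/\ell)\,\E\|\psi_k\|^2 .
\]
For the one possible $k$ with $y\in\Sigma_{k+1}\setminus\Sigma_k$, put instead $\Lambda'_k=\Lambda_k$, $\phi_k=\psi_k$ and $\chi_k=0$. In both cases set
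\[
\psi_{k+1}=P_{B_{k+1}}W_{\Lambda_{k+1}\Lambda_k'}(\phi_k-\chi_k).
\]
By (\ref{contr}), $\E\|\psi_k\|^2\leq1$ for all $k$, and $\E\|\psi_L\|^2\leq(1-c/\ell)^{L-1}\leq N^{-6}$.

The parts discarded by the projections $P_{B_k}$ are supported in $\cA$. They are unchanged by later operators $W$ and involve only phases in $\Lambda_L$, so $\Pi$ annihilates them. Therefore
\begin{equation}\label{split}
\Pi F=\sum_{k<L}\Pi W_{\Lambda_\infty\Lambda'_k}\chi_k+\Pi W_{\Lambda_\infty\Lambda_L}\psi_L .
\end{equation}

\emph{The truncated parts do not refocus.} Only the terms $j\leq\tau$ in the series (\ref{SW}) for $W_{\Lambda_\infty\Lambda'_k}\chi_k$ survive $\Pi$. Condition on $Y$ and $z_{\Lambda'_k}$, and let $\E'$ average over the other phases. Fix $f$ with $f^+=y$ and $j\geq1$, and put
\[
V_u=\big\bra f\big|\big(S^{\Lambda'_k}D_{\Lambda_\infty\setminus\Lambda'_k}\big)^ju\big\ket,\qquad\text{so that}\quad\sum_u|V_u|^2\leq1 .
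\]
Every monomial of $V_u$ in the new phases has degree $j$ and contains $z_u$. A given monomial thus occurs in at most $j$ of the $V_u$. By Parseval's identity and the Cauchy--Schwarz inequality,
\[
\E'\Big|\sum_u\chi_k(u)V_u\Big|^2\leq j\sum_u|\chi_k(u)|^2\,\E'|V_u|^2\leq j\,\delta^2\|\psi_k\|^2 .
\]
The term $j=0$ contributes at most $\delta^2\|\psi_k\|^2$. Summing over the orthogonal terms $j\leq\tau$ and over the $q$ edges $f$ gives
\[
\E\|\Pi W_{\Lambda_\infty\Lambda'_k}\chi_k\|^2\leq q\tau^2\delta^2 .
\]

Since $L\leq N$ and $q\leq N^6$, equation (\ref{split}) now yields
\[
\big(\E\|\Pi F\|^2\big)^{1/2}\leq L\sqrt q\,\tau\delta+N^{-3}\leq2N^{-3}.
\]
By (\ref{reduce}), $g_{N+1}(y)\leq4N^{-6}+2N^{-4}+e^{-\ell}\leq(N+1)^{-3}$. Every requirement that $d$ be large was uniform in $N$ and $C$. So $(H_N)$ holds for all $N$ once $d\geq d_0$, which proves the theorem.\qed

\begin{rem}
The proof gives $\bP(\varrho<\infty)\leq\varepsilon_d\to0$, uniformly over balanced coins. The uniform distribution of the phases is used throughout, through the orthogonality of distinct monomials.
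\end{rem}

\section{Appendix}

\noindent\textbf{Proof of Lemma \ref{iso}.}
On real symmetric matrices $0<Q\leq1$, consider
\[
G(Q)=\int\ln(\xi\cdot Q\xi)\,d\mu(\xi)-2\gamma\ln\det Q .
\]
We first show that $G(Q)\to\infty$ as $\det Q\to0$. Write the eigenvalues of $Q$ as $e^{-b_j}$, with $0=b_0\leq b_1\leq\dots\leq b_d$. Along a subsequence, the corresponding orthonormal eigenbases converge to a basis $(w_j)$. Let $i(\xi)$ be the first index with $\xi\cdot w_i\neq0$. Since $\mu$ has finite support, $\ln(\xi\cdot Q\xi)+b_{i(\xi)}$ is eventually bounded below on that support. Also $\mu\{i\geq j\}\leq\gamma(d-j+1)$, so
\[
\int b_{i(\xi)}\,d\mu=\sum_j(b_j-b_{j-1})\,\mu\{i\geq j\}\leq\gamma\sum_jb_j .
\]
Thus $G(Q)-\gamma\sum_jb_j$ is bounded below along the subsequence, which proves the claim.

Hence $G$ has a minimiser $Q$. Take $\bra\xi,v\ket=\xi\cdot Qv$. If $\bra v,v\ket=1$, the matrix $Q_s=Q-s\,(Qv)(Qv)^T$ is admissible for $0\leq s<1$, and $\det Q_s=(1-s)\det Q$. Therefore
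\[
0\leq\frac{d}{ds}G(Q_s)\Big|_{s=0}=2\gamma-\int\bra\hat\xi,v\ket^2d\mu(\xi),
\]
which is the assertion.\qed

\end{document}
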